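\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\YY}{\mathscr{Y}}
\newcommand{\SSS}{\mathfrak{S}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
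\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\title{BCOV invariant and derived equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Birational Calabi-Yau manifolds have the same BCOV invariant, and homological mirror symmetry suggests the same for derived equivalent ones. We show that this is false: the BCOV invariants of the Gross-Popescu threefold and of its dual abelian fibration differ by the factor $2^{24}$. The missing term is the torsion of integral cohomology. Once it is included, every derived equivalence preserves the BCOV invariant up to a unit on the locus of good reduction, with no exception for strict Calabi-Yau threefolds, and away from the torsion primes $p\leqslant n$ in dimension $n$. It follows that the Grassmannian and Pfaffian threefolds have exactly the same BCOV invariant.
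\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies how the BCOV invariant behaves under equivalences of derived categories.

The genus one free energy of the B-model was expressed by Bershadsky, Cecotti, Ooguri and Vafa \cite{bcov} as a product of holomorphic analytic torsions. It was turned into an invariant of the complex structure by Fang, Lu and Yoshikawa \cite{fly} in dimension three, and by Eriksson, Freixas i Montplet and Mourougane \cite{efm} in all dimensions. We write $\tau(X)$ for the logarithm of this invariant.

Zhang \cite{z} extended $\tau$ to pairs and computed its change under blow-ups. Building on this, Fu and Zhang \cite{fz} proved that $\tau$ is a birational invariant of Calabi-Yau manifolds.

In the picture proposed by Kontsevich \cite{kon}, the B-model depends only on the derived category $D^b(X)$. Birational Calabi-Yau threefolds are derived equivalent \cite{brid}, and the converse fails \cite{bc}. One is thus led to the following statement, which in dimension three would strengthen the theorem of Fu and Zhang.

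\begin{conj}
\label{conj}
If $X$ and $Y$ are Calabi-Yau manifolds with $D^b(X)\simeq D^b(Y)$, then $\tau(X)=\tau(Y)$.
\end{conj}

The closest earlier result is due to Maillot and R\"ossler \cite[Theorem 1.1]{mr}. For derived equivalent Calabi-Yau threefolds defined over a subfield $K$ of $\C$, they proved that $\tau(X)-\tau(Y)=\frac1N\log|\alpha|$ for some $N\geqslant1$ and $\alpha\in K^\times$. Their theorem leaves $\alpha$ undetermined.

We disprove Conjecture \ref{conj} and identify the term that it omits. With this term included, we show that $\alpha$ is a unit wherever both varieties have good reduction. For several families of non-birational pairs, this forces an exact equality.

\head{BCOV invariant}
A Calabi-Yau manifold is here a connected complex projective manifold with trivial canonical bundle. A Calabi-Yau threefold is \emph{strict} if $b_1=0$.

For a Hermitian holomorphic vector bundle $E$ over a compact K\"ahler manifold $X$, set
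\begin{equation}
\theta(X,E)=\sum_j(-1)^j\,j\,\log\det{}'\Delta^E_j ,
\end{equation}
where $\Delta^E_j$ is the Dolbeault Laplacian on $(0,j)$-forms and $\det'$ is the zeta-regularized product of the non-zero eigenvalues.

Let $X$ be an $n$-dimensional Calabi-Yau manifold with a Ricci flat metric. Let $v_k(X)$ be the $L^2$-covolume of the image of $H^k(X,\Z)$ in $H^k(X,\mathbb{R})$. We use the normalization of \cite{z}, in which $v_kv_{2n-k}=1$. Then
\begin{equation}
\label{eq-tau}
\tau(X)=\sum_i(-1)^i\,i\,\theta(X,\Omega^i_X)+\sum_k(-1)^kk\log v_k(X)+\frac{\chi(X)}{12}\log\frac{\mathrm{Vol}(X)}{(2\pi)^n} .
\end{equation}
The normalizations of \cite{efm,efm2} differ from this one by derived invariants (Lemma \ref{lem-quad}), so our results hold for them too.

\head{A counterexample}
Gross and Popescu \cite{gpo} constructed a simply connected Calabi-Yau threefold $X=V^1_{8,y}$, depending on a general point $y\in\PP^2$, which is fibered by $(1,8)$-polarized abelian surfaces. The group $G=(\Z/8)^2$ acts freely on $X$. Bak \cite{bak} and Schnell \cite{sch} proved that $Y=X/G$ is the dual fibration and that $D^b(X)\simeq D^b(Y)$.

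\begin{thm}
\label{thm-counter}
For this pair of strict Calabi-Yau threefolds,
\begin{equation}
\tau(X)-\tau(Y)=24\log2 .
\end{equation}
In particular, Conjecture \ref{conj} is false.
\end{thm}

\head{Corrected BCOV invariant}
Let $t_k(X)$ be the order of the torsion subgroup of $H^k(X,\Z)$.

\begin{defn}
The corrected BCOV invariant of $X$ is
\begin{equation}
\widehat\tau(X)=\tau(X)-\sum_k(-1)^kk\log t_k(X) .
\end{equation}
\end{defn}

Thus $v_k$ is replaced by $v_k/t_k$, the ratio that occurs in Cheeger's formula for the Reidemeister torsion \cite{che}. For a strict Calabi-Yau threefold, $t_2=t_5=|H_1(X,\Z)|$ and $t_3=t_4=|\Br(X)|$. Addington \cite{add} showed that the product of these two orders is a derived invariant. Hence, for derived equivalent strict threefolds,
\begin{equation}
\label{eq-H1}
\widehat\tau(X)-\widehat\tau(Y)=\tau(X)-\tau(Y)+4\log\frac{|H_1(X,\Z)|}{|H_1(Y,\Z)|} .
\end{equation}
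For the Gross-Popescu pair, the last term is $-4\log64$. So Theorem \ref{thm-counter} says precisely that $\widehat\tau(X)=\widehat\tau(Y)$.

\head{Derived invariance up to units}
Let $S$ be a regular integral scheme, flat and quasi-projective over $\Z$. Let $\XX\to S$ and $\YY\to S$ be smooth projective morphisms of relative dimension $n$. We assume that their fibers $X_s$, $Y_s$ over all $s\in S(\C)$ are Calabi-Yau manifolds.

Let $\Sigma$ be the set of primes $p\leqslant n$ that divide some $t_k(X_s)$ or $t_k(Y_s)$. If the fibers are strict Calabi-Yau threefolds, we set $\Sigma=\emptyset$ instead. Let $S[1/\Sigma]$ be the complement in $S$ of the fibers over $\Sigma$.

\begin{thm}
\label{thm-unit}
Assume that $D^b(X_{s_0})\simeq D^b(Y_{s_0})$ for one point $s_0\in S(\C)$ lying over the generic point of $S$. Then there are an integer $N\geqslant1$ and an invertible regular function $u$ on $S[1/\Sigma]$ such that
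\begin{equation}
\widehat\tau(X_s)-\widehat\tau(Y_s)=\frac1N\log|u(s)|\qquad\text{for all } s\in S(\C).
\end{equation}
\end{thm}

The equivalence is not assumed to extend over $S$, or to exist in any positive characteristic. The proofs of Theorems \ref{thm-counter} and \ref{thm-unit} are independent. The first is analytic and the second is $p$-adic, and they produce the same correction.

\begin{cor}
\label{cor}
Assume in addition that $\Sigma=\emptyset$, that $S\to\Spec\Z$ is surjective, and that every invertible regular function on $S_\C$ is constant. Then $\widehat\tau(X_s)=\widehat\tau(Y_s)$ for all $s\in S(\C)$.
\end{cor}

Indeed, $u$ is then a rational number which is a unit at every prime.

\head{Exact equalities}
Corollary \ref{cor} applies to pairs that are not birational, and so lie outside the scope of \cite{fz}.

\begin{thm}
\label{thm-ex}
We have $\tau(X)=\tau(Y)$ for every smooth pair of threefolds $(X,Y)$ of the following types:
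\begin{itemize}
\item[a)] dual linear sections of $\mathrm{Gr}(2,7)$ and of the Pfaffian variety \cite{bc};
\item[b)] the pairs in the two $G_2$-Grassmannians \cite{imou,kuz};
\item[c)] the pairs in $\mathrm{Gr}(2,5)$ and $\mathrm{Gr}(3,5)$ of \cite{kr}.
\end{itemize}
\end{thm}

We expect $\widehat\tau$ to be a derived invariant of all strict Calabi-Yau threefolds, but we do not prove this. Theorem \ref{thm-unit} says nothing at places of bad reduction, and does not determine $u$ when $S$ has non-trivial units.

Our main tools are the following:
\begin{itemize}
\item[-] for Theorem \ref{thm-counter}, the immersion formula of Bismut and Lebeau \cite{bl}, combined with a twisted vector field along the fibers;
\item[-] for Theorem \ref{thm-unit}, the arithmetic Riemann-Roch theorem \cite{gs}, whose use together with Hochschild homology goes back to \cite{mr};
\item[-] also for Theorem \ref{thm-unit}, the construction of Breuil-Kisin cohomology from topological periodic homology by Bhatt, Morrow and Scholze \cite{bms2}. Its categorical nature has been exploited for other purposes in \cite{ab,mat}.
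\end{itemize}

\head{Notations}
We write $H^{i,j}(X)=H^j(X,\Omega^i_X)$, and $h^{i,j}$, $b_k$ for the Hodge and Betti numbers. The letter $p$ is reserved for a prime. Powers of lines are tensor powers, and signs are ignored in isomorphisms of determinant lines. We put $dd^c=\overline\partial\partial/2\pi\sqrt{-1}$. A characteristic class of a Hermitian bundle stands for its Chern-Weil form.

\section{Preliminaries}

\subsection{Analytic torsion}

Let $Y$ be a compact K\"ahler manifold of dimension $n$. Serre duality identifies the spectra of the Laplacians, and gives
\begin{equation}
\label{eq-serre}
\theta(Y,E^*\otimes K_Y)=(-1)^{n+1}\theta(Y,E).
\end{equation}

Consider an exact sequence $0\to E'\to E\to E''\to0$ of Hermitian bundles. Each invariant polynomial $\phi$ has a Bott-Chern class $\widetilde\phi$, defined modulo the images of $\partial$ and $\overline\partial$ \cite{bgs}. It satisfies
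\begin{equation}
\label{eq-bc}
dd^c\widetilde\phi=\phi(E)-\phi(E'\oplus E''),\qquad
\widetilde{\phi\psi}=\widetilde\phi\,\psi(E)+\phi(E'\oplus E'')\,\widetilde\psi .
\end{equation}

Call $E$ acyclic if $H^\bullet(Y,E)=0$. In that case $\theta(Y,E)$ is the logarithm of the squared Quillen norm of $1$. We need two comparison theorems for Quillen metrics, in the acyclic case only.

\begin{thm}[{\cite[Part III]{bgs}}]
\label{thm-bgs}
If $E'$, $E$ and $E''$ are acyclic, then
\[
\theta(Y,E)-\theta(Y,E')-\theta(Y,E'')=-\int_Y\Td(TY)\,\widetilde\ch .
\]
\end{thm}

Now let $n=3$. Let $P$ be a Hermitian bundle of rank $2$, with a section $s$ vanishing transversally along a curve $Z$. We give the normal bundle $N_Z$ the metric for which $ds:N_Z\to P|_Z$ is an isometry, and we give $TZ$ any metric. Let $\widetilde\Td_Z$ be the Bott-Chern class of $0\to TZ\to TY|_Z\to N_Z\to0$. Let $g_s$ be the Euler-Green current of $s$. It has bidegree $(1,1)$ and satisfies
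\begin{equation}
\label{eq-green}
dd^cg_s=\delta_Z-c_2(P).
\end{equation}
The singular Bott-Chern current of the Koszul complex of $s$ is $\Td(P)^{-1}g_s$ by \cite[Theorem 3.17]{bgs2}. So \cite[Theorem 0.1]{bl}, together with the anomaly formulas, takes the following form.

\begin{thm}
\label{thm-bl}
Let $F$ be a flat unitary bundle of rank $\rho$ such that $F|_Z$ and all $\Lambda^kP^*\otimes F$ are acyclic. Then
\begin{multline*}
\sum_{k=0}^2(-1)^k\theta(Y,\Lambda^kP^*\otimes F)-\theta(Z,F)\\
=\rho\int_Y\Td(TY)\Td(P)^{-1}g_s-\rho\int_Z\Td(N_Z)^{-1}\widetilde\Td_Z+c\,\rho\deg N_Z ,
\end{multline*}
where $c$ is a universal constant coming from the $R$-genus.
\end{thm}

\subsection{Hochschild homology}

Let $X$ be a smooth projective variety of dimension $n$ over a field of characteristic zero, with trivial canonical bundle. Its Hochschild homology is $\HH_r(X)=\bigoplus_{i-j=r}H^{i,j}(X)$. Set
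\begin{equation}
\mu(X)=\bigotimes_r\big(\det\HH_r(X)\big)^{(-1)^rr},\qquad\kappa(X)=\HH_n(X)=H^0(X,K_X).
\end{equation}
By Orlov's theorem, a derived equivalence is a Fourier-Mukai functor $\Phi$. It induces isomorphisms on each $\HH_r$, hence on $\mu$ and $\kappa$.

Over $\C$, call a number \emph{quadratic} if it is of the form $\sum(-1)^{i+j}\phi(i,j)h^{i,j}(X)$, where $\phi$ is a real polynomial of degree at most $2$ depending only on $n$. Examples are $\chi(X)$ and $\sum(-1)^kk^2b_k$. The differences between the normalizations of $\tau$ in \cite{z,efm,efm2} are quadratic, as recorded in \cite[Introduction]{z} and \cite[\S2.2]{efm2}.

\begin{lem}
\label{lem-quad}
Quadratic numbers are derived invariants of Calabi-Yau manifolds.
\end{lem}
\begin{proof}
Put $x=i-n/2$ and $y=j-n/2$. The polynomials $1$ and $(x-y)^2$ give combinations of the numbers $\dim\HH_r$. The polynomials $x$ and $y$ give $0$ by Serre duality. Since $c_1(X)=0$, the polynomials $x^2$ and $y^2$ give $n\chi(X)/12$ by the Libgober-Wood identity \cite{lw}. These six polynomials span the space of all $\phi$.
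\end{proof}

We equip $\mu(X)$ and $\kappa(X)$ with their $L^2$-metrics. Complex conjugation is an isometry $\HH_r\to\HH_{-r}$. So the metric on $\mu(X)$ is characterized by $|a\otimes\overline a^{-1}|=1$ for $0\neq a\in\det\HH_r$. The metric on $\kappa(X)$ is $|\int_X\eta\wedge\overline\eta|$ up to a factor depending on $n$.

\begin{lem}
\label{lem-isom}
An equivalence $\Phi:D^b(X)\to D^b(Y)$ induces isometries $\mu(X)\to\mu(Y)$ and $\kappa(X)\to\kappa(Y)$.
\end{lem}
\begin{proof}
Up to multiplication by $\sqrt{\Td}$ on both sides, $\Phi$ acts on $\HH_r$ by the correspondence $\Phi^{\dR}$ given by the Mukai vector of its kernel in algebraic de Rham cohomology \cite[Theorem 1.2]{ms}, \cite{ram}. Multiplication by $\sqrt{\Td}$ is unipotent, so it does not affect $\det\HH_r$.

Let $\Phi^B$ be the same correspondence in Betti cohomology. Then $\Phi^{\dR}=D_Y\Phi^BD_X^{-1}$, where $D_X$ multiplies $H^{i,j}(X)$ by $(2\pi\sqrt{-1})^i$. The symmetry $h^{i,j}=h^{n-j,n-i}$ gives
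\[
\sum_{i-j=r}i\,h^{i,j}=\frac{n+r}2\dim\HH_r .
\]
So $D_X$ and $D_Y$ have the same determinant on $\HH_r$, and $\Phi^{\dR}=\Phi^B$ on $\det\HH_r$. Finally, $\Phi^B$ commutes with complex conjugation and preserves the Mukai pairing \cite[\S5.2]{huy}. These two properties give the two isometries.
\end{proof}

\subsection{Determinants of modules}

Let $A$ be a regular domain with fraction field $\mathrm{Frac}\,A$. The determinant \cite{km} of a finitely generated $A$-module $M$ is an invertible submodule $\det M$ of the line $\det(M\otimes\mathrm{Frac}\,A)$. It is multiplicative in exact sequences, and is determined by its localizations at the primes of height one. For $A=\Z$ or $\Z_p$,
\begin{equation}
\label{eq-dettors}
\det M=|M_{\mathrm{tors}}|^{-1}\det(M/M_{\mathrm{tors}}).
\end{equation}

Let $K$ be a finite extension of $\Q_p$ with ring of integers $R$, and fix a uniformizer. Let $W$ be the ring of Witt vectors of the residue field. Set $\SSS=W[[z]]$. The kernel of the map $\SSS\to R$ sending $z$ to the uniformizer is generated by an Eisenstein polynomial $\xi$. Let $\varphi$ be the Frobenius of $\SSS$, with $\varphi(z)=z^p$.

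Suppose that $M$ is a finitely generated $\SSS$-module with $M[1/p]$ free. Then its $\xi$-torsion $M[\xi]$ has finite length. Since determinants commute with derived base change, we have an equality of $R$-lattices
\begin{equation}
\label{eq-basechange}
(\det M)\otimes_\SSS R=\det(M/\xi M)\otimes\det(M[\xi])^{-1}.
\end{equation}

\begin{lem}
\label{lem-frob}
Let $g\in(\mathrm{Frac}\,\SSS)^\times$. If $\varphi(g)/g$ is a unit of $\SSS[1/\varphi(\xi)]$, then $g\in p^\Z\SSS^\times$.
\end{lem}
\begin{proof}
By Weierstrass preparation, it suffices to show that $g$ has no zero or pole in the open unit disc. Comparing orders at $z=0$ excludes the origin. Suppose that $g$ has other zeros or poles, and let $r_1$ and $r_2$ be their smallest and largest absolute values. Then $\varphi(g)/g$ has a zero or pole of absolute value $r_1$, and another of absolute value $r_2^{1/p}>r_1$. This is impossible, as all roots of $\varphi(\xi)$ have the same absolute value.
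\end{proof}

\subsection{Breuil-Kisin cohomology}
\label{ss-bk}

Let $\XX$ be smooth and projective over $R$, of relative dimension $n$, with generic fiber $X$. Let $R\Gamma_\SSS(\XX)$ be the Breuil-Kisin cohomology of \cite[Theorem 1.2]{bms2}, and set
\[
M^k=M^k(\XX)=H^k\big(\varphi^*R\Gamma_\SSS(\XX)\big).
\]
We write $\THH$ and $\TP$ for the $p$-completed topological Hochschild and periodic homology of $\XX$ relative to $\mathbb{S}[z]$. We write $\HH$, $\HC^-$ and $\HP$ for the Hochschild, negative cyclic and periodic homology of $\XX$ over $R$. All five are functorial for $R$-linear Fourier-Mukai functors. We use the following results of \cite{bms1} and \cite[Theorems 1.2, 1.12, 1.17, Proposition 9.14 and \S11]{bms2}.

\begin{itemize}
\item[(P1)] The $M^k$ form a graded algebra, functorial in $\XX$. Each $M^k$ is finitely generated, and free after inverting $p$. There is a multiplicative Frobenius $\varphi^*M^k\to M^k$, which is an isomorphism after inverting $\varphi(\xi)$.

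\item[(P2)] The derived reduction of $\varphi^*R\Gamma_\SSS(\XX)$ modulo $\xi$ is $R\Gamma_\dR(\XX/R)$. In particular $M^k=0$ for $k>2n$. There is an unramified extension of discrete valuation rings $\SSS_{(p)}\to W(\C_p^\flat)$ with
\[
M^k\otimes_\SSS W(\C_p^\flat)=H^k_{\text{\'et}}(X_{\overline K},\Z_p)\otimes_{\Z_p}W(\C_p^\flat).
\]
Both comparisons are multiplicative and functorial.

\item[(P3)] The cofiber of multiplication on $\THH$ by a class of degree $2$ coming from $\Spec R$ is $\HH$. The cofiber of $\xi$ on $\TP$ is $\HP$. There are compatible complete exhaustive filtrations $\Fil^m$, $m\in\Z$, with
\begin{gather*}
\gr^m\TP=\varphi^*R\Gamma_\SSS(\XX)[2m],\\
\gr^m\HP=R\Gamma(\XX,\Omega^\bullet)[2m],\qquad
\gr^m\HC^-=R\Gamma(\XX,\Omega^{\geqslant m})[2m].
\end{gather*}

\item[(P4)] After the faithfully flat extension $\SSS\to A_{\inf}$, the spectral sequence of the filtration on $\TP$ carries Adams operations. An element $\gamma\in\Z_p^\times$ acts on $\gr^m$ by $\gamma^m$.
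\end{itemize}

The differentials of this spectral sequence go from a subquotient of $M^k$ in $\gr^m$ to a subquotient of $M^{k+2j+1}$ in $\gr^{m+j}$, with $1\leqslant j\leqslant n-1$. By (P4), such a differential is killed by $\gamma^j-1$ for all $\gamma\in\Z_p^\times$.

\section{BCOV torsion of abelian fibrations}

In this section, $Y$ is a Calabi-Yau threefold and $f:Y\to\PP^1$ is a surjective morphism such that
\begin{itemize}
\item[-] the smooth fibers of $f$ are abelian surfaces;
\item[-] near each critical point, $f=z_1z_2$ in suitable local coordinates $(z_1,z_2,z_3)$;
\item[-] the critical locus $Z$ is a disjoint union of elliptic curves.
\end{itemize}
We write $\OO(k)=f^*\OO_{\PP^1}(k)$ and $E(k)=E\otimes\OO(k)$. We identify $f^*T\PP^1$ with $\OO(2)$.

\subsection{A twisted vector field}

\begin{lem}
\label{lem-L}
For some integer $a$, there is a subbundle $L\simeq\OO(-a)$ of $TY$ such that $df(L)=0$ and $L|_Z=TZ$.
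\end{lem}
\begin{proof}
The kernel $V$ of $df:TY\to\OO(2)$ is locally free. Near $Z$ it is generated by $\partial_3$ and $z_1\partial_1-z_2\partial_2$. Its dual is the sheaf $\Omega^1_f(\log)$ of relative logarithmic forms, whose determinant is $\OO(2)$.

Set $V_0=f_*\Omega^1_f(\log)$. By \cite{st}, $f_*\Omega^i_f(\log)$ is the $i$-th step of the Hodge filtration on the canonical extension of $R^if_*\C$. The local monodromies are unipotent, so canonical extensions commute with exterior powers. Hence $\Lambda^2V_0\to f_*\Omega^2_f(\log)$ is an isomorphism. It follows that $f^*V_0\to\Omega^1_f(\log)$ is an isomorphism on determinants. Thus $V=f^*V_0^*$.

The map $V\to TY$ is injective on fibers outside $Z$. Along a component $C$ of $Z$, its image is $TC$. Its kernel is then a line bundle of degree $0$ inside the trivial bundle $V|_C$. So it is a constant line in the fiber of $V_0^*$ at $f(C)$. For $a\gg0$, a general section of $V_0^*\otimes\OO_{\PP^1}(a)$ vanishes nowhere and avoids these finitely many lines. Its pull-back spans $L$.
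\end{proof}

\subsection{Localization at the critical locus}

\begin{thm}
\label{thm-loc}
Let $F$ be a flat unitary bundle over $Y$, isometrically isomorphic to its dual. Assume that $R^\bullet f_*F=0$ and $H^\bullet(Z,F)=0$. Then each $\Omega^i_Y\otimes F$ is acyclic. For a Ricci flat metric on $Y$ and a flat metric on $Z$, we have
\begin{equation}
\label{eq-loc}
\sum_{i=0}^3(-1)^i\,i\,\theta(Y,\Omega^i_Y\otimes F)=-\theta(Z,F).
\end{equation}
\end{thm}

\begin{proof}
Let $\rho$ be the rank of $F$, and write $\vartheta(E)=\theta(Y,E\otimes F)$. The number $\theta(Z,F)$ does not depend on the flat metric, since the zeta function of an acyclic flat bundle on a torus vanishes at $0$.

\step{1} We choose metrics.

Let $L$ be as in Lemma \ref{lem-L}. Set $Q=TY/L$ and $P=Q^*(2)$. Then $Q|_Z=N_Z$. The differential $df$ defines a section $s$ of $P$ that vanishes transversally along $Z$. Its derivative $ds:Q|_Z\to P|_Z$ is the Hessian of $f$.

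We give each $\OO(k)$ the pull-back of the Fubini-Study metric, and set $h=c_1(\OO(1))$. Note that $h\wedge h=0$. The metric of $L$ restricts to a flat metric on $TZ$, and this is the one we use. We choose a metric on $Q$ such that
\begin{itemize}
\item[(i)] $L\otimes\det Q\to\det TY$ is an isometry;
\item[(ii)] on each component of $Z$, the map $ds$ is a constant multiple of an isometry.
\end{itemize}
To construct it, first choose a metric on $Q|_Z$ for which $ds$ is an isometry, by reducing the structure group from $O(2,\C)$ to $O(2)$. The induced metric on $\det Q|_Z$ is flat, as is the one prescribed by (i). So they agree after rescaling by a constant on each component. Extend the metric to $Y$ and correct it by a conformal factor.

As the metric on $Y$ is Ricci flat, $\det TY$ is isometrically trivial. By (i), we have isometries
\begin{equation}
\label{eq-iso}
Q^*=Q(-a),\qquad P^*=Q(-2),\qquad\Lambda^2P^*=\OO(a-4).
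\end{equation}
Since $h\wedge h=0$, we also have the equalities of forms
\begin{equation}
\label{eq-forms}
c_1(L\oplus Q)=c_1(TY)=0,\qquad c_1(P)^2=0,\qquad c_2(L\oplus Q)=c_2(P)=c_2(Q).
\end{equation}

\step{2} We prove the acyclicity.

Call $E$ admissible if $E(k)\otimes F$ is acyclic for all $k$. By Serre duality, the dual of an admissible bundle is admissible. The bundle $\OO$ is admissible because $R^\bullet f_*F=0$. The Koszul resolution
\[
0\to\Lambda^2P^*\to P^*\to\OO\to\OO_Z\to0
\]
and the vanishing of $H^\bullet(Z,F)$ show that $Q$ is admissible. Hence so are $TY\simeq\Omega^2_Y$ and $\Omega^1_Y$.

By \eqref{eq-serre}, $\vartheta(E^*)=\vartheta(E)$ for every $E$. The left hand side of \eqref{eq-loc} is therefore
\begin{equation}
\label{eq-lhs}
\vartheta(TY)-3\vartheta(\OO).
\end{equation}

\step{3} We show that $\vartheta(\OO(k))$ and $\vartheta(Q(k))$ are independent of $k$.

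The Euler sequence $0\to\OO_{\PP^1}(-1)\to\OO_{\PP^1}^2\to\OO_{\PP^1}(1)\to0$ is $SU(2)$-invariant. So the pull-back of its class $\widetilde\ch$ is represented by $\alpha+\beta h$ with $\alpha,\beta$ constant.

Let $E$ be admissible. Tensor the pulled-back sequence with $E(k)\otimes F$ and apply Theorem \ref{thm-bgs}. By Riemann-Roch, the resulting integral is a combination of the Euler characteristics of $E(k)\otimes F$ and $E(k+1)\otimes F$. Both vanish. Thus $k\mapsto\vartheta(E(k))$ is an affine function.

On the other hand, $\vartheta(\OO(k))=\vartheta(\OO(-k))$, and $\vartheta(Q(k))=\vartheta(Q(-a-k))$ by \eqref{eq-iso}. An affine function that is invariant under a reflection is constant.

\step{4} We apply Theorem \ref{thm-bgs} to $0\to L\to TY\to Q\to0$.

In this step and the next, $\widetilde c_1$, $\widetilde c_2$, $\widetilde\ch$ and $\widetilde\Td$ refer to this sequence. By (i), $\widetilde c_1=0$. For bundles of rank $3$, we have modulo $c_1$
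\[
\ch_2=-c_2,\qquad\ch_4=\tfrac1{12}c_2^2 ,
\]
and $\Td=1+\frac1{12}c_2$ in degrees at most $3$. By \eqref{eq-bc} and \eqref{eq-forms},
\[
\widetilde\ch_2=-\widetilde c_2,\qquad\widetilde\ch_4=\tfrac1{12}\big(c_2(TY)+c_2(Q)\big)\,\widetilde c_2 .
\]
The component of $\Td(TY)\widetilde\ch$ of bidegree $(3,3)$ is thus $\frac1{12}c_2(Q)\widetilde c_2$. Using Step 3, we get
\begin{equation}
\label{eq-A}
\vartheta(TY)-\vartheta(\OO)-\vartheta(Q)=-\frac\rho{12}\int_Yc_2(Q)\,\widetilde c_2 .
\end{equation}

\step{5} We apply Theorem \ref{thm-bl} to the section $s$.

The normal bundle $N_Z$ has degree $0$ on each component, so the last term in Theorem \ref{thm-bl} vanishes. By \eqref{eq-forms}, the component of $\Td(TY)\Td(P)^{-1}$ of bidegree $(2,2)$ is
\[
\tfrac1{12}\big(c_2(TY)-c_2(Q)\big)=\tfrac1{12}dd^c\widetilde c_2 .
\]
So \eqref{eq-green} gives
\[
\int_Y\Td(TY)\Td(P)^{-1}g_s=\frac1{12}\int_Z\widetilde c_2-\frac1{12}\int_Yc_2(Q)\,\widetilde c_2 .
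\]
By (ii), the metric on $N_Z$ used in Theorem \ref{thm-bl} is a locally constant multiple of the metric of $Q|_Z$. Rescaling it by a constant changes the integral over a component of $Z$ by a combination of the degrees of $TZ$ and $N_Z$, which are zero. We may thus replace $\widetilde\Td_Z$ by $\widetilde\Td|_Z=\frac1{12}\widetilde c_2|_Z$, and obtain
\[
\int_Z\Td(N_Z)^{-1}\widetilde\Td_Z=\frac1{12}\int_Z\widetilde c_2 .
\]
With \eqref{eq-iso} and Step 3, Theorem \ref{thm-bl} now reads
\begin{equation}
\label{eq-B}
2\vartheta(\OO)-\vartheta(Q)-\theta(Z,F)=-\frac\rho{12}\int_Yc_2(Q)\,\widetilde c_2 .
\end{equation}
Subtracting \eqref{eq-B} from \eqref{eq-A} shows that \eqref{eq-lhs} equals $-\theta(Z,F)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-counter}}

We use the following properties of $X=V^1_{8,y}$. They are established in \cite{gpo,gpa} and collected in \cite{sch}.
\begin{itemize}
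\item[-] $X$ is simply connected and $h^{1,1}=h^{1,2}=2$. In particular $\chi(X)=0$.
\item[-] There is a $G$-equivariant morphism $X\to\PP^7$, where two generators of $G$ lift to matrices whose commutator is a primitive eighth root of unity. We denote the hyperplane class by $H$.
\item[-] There is a $G$-invariant fibration $\widetilde f:X\to\PP^1$ by abelian surfaces. On the smooth fibers, $G$ acts by translations.
\item[-] There are eight singular fibers. Each is an elliptic translation scroll, that is, the union of the lines joining $x$ and $x+e$ as $x$ runs over an elliptic normal curve $C_m\subset\PP^7$. Its singular locus is $C_m$, on which $G$ acts as the group $C_m[8]$ of translations.
\end{itemize}

The divisor $2x+(x+e)+(x-e)$ on $C_m$ spans a $\PP^3$. So the two branches of the scroll cross normally along $C_m$. Hence the induced fibration $f:Y=X/G\to\PP^1$ satisfies the assumptions of this section, with $Z=\bigsqcup_{m=1}^8C_m/G$.

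\begin{proof}[Proof of Theorem \ref{thm-counter}]
Let $\pi:X\to Y$ be the quotient map. Choose a Ricci flat metric on $Y$ and pull it back to $X$. We have $\pi_*\OO_X=\OO_Y\oplus F$, where $F$ is the sum of the flat line bundles given by the $63$ non-trivial characters of $G$. It is isometric to its dual.

\step{1} We compare the analytic torsions.

The sheaves $R^j\widetilde f_*\OO_X=R^j\widetilde f_*K_X$ are torsion-free \cite{kol}, and $G$ acts trivially on their generic fibers. So $R^\bullet f_*F=0$. Likewise $G$ acts trivially on $H^\bullet(C_m,\OO)$, so $H^\bullet(Z,F)=0$. Theorem \ref{thm-loc} gives
\begin{align*}
\sum_i(-1)^i\,i\,\big(\theta(X,\Omega^i_X)-\theta(Y,\Omega^i_Y)\big)&=-\theta(Z,F)\\
&=\sum_{m=1}^8\big(\log\det{}'\Delta_{C_m}-\log\det{}'\Delta_{C_m/G}\big),
\end{align*}
where $C_m$ carries the pull-back of the flat metric of $C_m/G$.

The torus $C_m/G=C_m/C_m[8]$ is a copy of $C_m$ with all lengths divided by $8$. Its eigenvalues are those of $C_m$ multiplied by $64$. The zeta function of a flat torus takes the value $-1$ at $0$. So each of the eight terms equals $\log64$, and the sum is $48\log2$.

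\step{2} We compare the covolumes.

By Theorem \ref{thm-loc}, $\pi^*$ is an isomorphism on rational cohomology. Since $v_kv_{6-k}=1$ and $b_1=0$, for both threefolds
\[
\sum_k(-1)^kk\log v_k=-6\log v_0-2\log v_2 .
\]
The map $\pi^*$ multiplies $L^2$-norms by $\sqrt{64}=8$. Hence $v_0(X)=8v_0(Y)$ and $v_2(X)=8^2v_2(Y)/I$, where $I$ is the index of $\pi^*\Pic(Y)$ in the torsion-free group $\Pic(X)=H^2(X,\Z)$.

The group $G$ acts trivially on $\Pic(X)$. The subgroup $\pi^*\Pic(Y)$ is the kernel of the obstruction to linearization
\[
\Pic(X)\to H^2(G,\C^\times)\simeq\Z/8 .
\]
The class of $H$ goes to a generator, because its commutator has order $8$. So $I=8$. The covolume terms of $X$ and $Y$ therefore differ by $-8\log8=-24\log2$.

\smallskip
The last term of \eqref{eq-tau} vanishes for $X$ and $Y$. We conclude that $\tau(X)-\tau(Y)=48\log2-24\log2$.
\end{proof}

\section{Derived equivalence and good reduction}

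\subsection{Several determinant lines}
\label{ss-lines}

Let $X$ be a smooth projective geometrically connected variety of dimension $n$ over a field of characteristic zero, with trivial canonical bundle. Set
\begin{equation}
\lambda(X)=\bigotimes_i\big(\det R\Gamma(X,\Omega^i)\big)^{(-1)^ii},\qquad
\nu(X)=\bigotimes_k\big(\det H^k_\dR(X)\big)^{(-1)^kk}.
\end{equation}
The Hodge filtration and the identity $2i=(i-j)+(i+j)$ give
\begin{equation}
\label{eq-split}
\lambda(X)^2=\mu(X)\otimes\nu(X).
\end{equation}
Over $\C$, this is an isometry for the $L^2$-metrics. The factor $\mu(X)$ is categorical and the factor $\nu(X)$ is not. We trivialize $\nu(X)^2$ by means of integral cohomology.

Fix a projective embedding, with hyperplane class $h$. For $k\leqslant n$, consider the pairing $(x,y)\mapsto\int h^{n-k}xy$ on $H^k$. It is non-degenerate by hard Lefschetz. Let $e_k$ be the absolute value of its discriminant on integral cohomology modulo torsion. The integers $e_k$ and $t_k$ can be read off from the \'etale cohomology of the geometric fiber. So they are defined over any field of characteristic zero, and are constant in families over a connected $\Q$-scheme.

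We define $\epsilon_k\in(\det H^k_\dR(X))^2$ using the algebraic de Rham pairings.
\begin{itemize}
\item[-] For $k\leqslant n$, the discriminant of the above pairing takes the value $e_k/t_k^2$ on $\epsilon_k$.
\item[-] For $k>n$, Poincar\'e duality sends $\epsilon_k\otimes\epsilon_{2n-k}$ to $(t_kt_{2n-k})^{-2}$.
\end{itemize}
Set $\epsilon_X=\bigotimes_k\epsilon_k^{(-1)^kk}\in\nu(X)^2$. This construction works in families.

Over $\C$, let $\sigma_k$ generate the determinant of $H^k(X,\Z)$ modulo torsion. The algebraic trace is $(2\pi\sqrt{-1})^{-n}\int_X$, and the algebraic class $h$ is $2\pi\sqrt{-1}$ times the Betti class. Hence $\epsilon_k=\pm(2\pi\sqrt{-1})^{kb_k}t_k^{-2}\sigma_k^2$. It follows that
\begin{equation}
\label{eq-eps}
\frac12\log|\epsilon_X|=\sum_k(-1)^kk\,(\log v_k-\log t_k)+\text{(a quadratic number)}.
\end{equation}

\subsection{Integral structures}

We keep the notations of \S\ref{ss-bk}, and assume that $X$ is as in \S\ref{ss-lines}, with an embedding that comes from $\XX\subset\PP^d_R$. The model $\XX$ defines lattices $\lambda(\XX)\subset\lambda(X)$ and $\kappa(\XX)=H^0(\XX,\Omega^n)\subset\kappa(X)$. Set
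\begin{equation}
\Lambda_k=(\det M^k)\otimes_\SSS R\subset\det H^k_\dR(X).
\end{equation}

\begin{lem}
\label{lem-Lambda}
For every $k$, we have $\Lambda_k^2=R\,\epsilon_k$.
\end{lem}
\begin{proof}
Consider two free $\SSS$-modules of rank one, each with a Frobenius that is an isomorphism after inverting $\varphi(\xi)$. By Lemma \ref{lem-frob}, a non-zero Frobenius-equivariant map between them, defined over $\mathrm{Frac}\,\SSS$, is $p^c$ times an isomorphism for some $c\in\Z$. The integer $c$ can be computed at the prime $(p)$. For the maps below, (P2) then computes it in \'etale cohomology.

Applied to the unit $\SSS\to\det M^0$, this shows that $\Lambda_0=R$.

By (P2) and Nakayama's lemma, $\mathbb{L}=M^2(\PP^d_R)$ is free of rank one. It specializes to the lattices generated by $h$ in de Rham and in \'etale cohomology. For $k\leqslant n$, the product $M^k\otimes M^k\otimes\mathbb{L}^{n-k}\to M^{2n}$ has a discriminant
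\[
(\det M^k)^2\otimes\mathbb{L}^{(n-k)b_k}\dashrightarrow(\det M^{2n})^{b_k}.
\]
By \eqref{eq-dettors}, the corresponding $c$ is the $p$-adic valuation of $e_k/t_k^2$. Reducing modulo $\xi$, we see that the de Rham discriminant maps $\Lambda_k^2$ onto $e_kt_k^{-2}\Lambda_{2n}^{b_k}$.

For $k=0$, this says that $h^n$ generates $e_0\Lambda_{2n}$. The trace of $h^n$ is $e_0$, so the trace maps $\Lambda_{2n}$ onto $R$. The lemma follows for $k\leqslant n$.

For $k>n$, we apply the same argument to $M^k\otimes M^{2n-k}\to M^{2n}$. Poincar\'e duality is unimodular on \'etale cohomology modulo torsion. So it maps $\Lambda_k\otimes\Lambda_{2n-k}$ onto $(t_kt_{2n-k})^{-1}R$, as required.
\end{proof}

\begin{lem}
\label{lem-degen}
The spectral sequence of the filtration on $\TP$ degenerates after inverting $p$. It also degenerates after localizing at $(p)$ in each of the following cases:
\begin{itemize}
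\item[1)] $p>n$;
\item[2)] $p$ divides no $t_k$;
\item[3)] $n=3$, $b_1=0$ and $\Pic(X)=\Pic(X_{\overline K})$.
\end{itemize}
\end{lem}
\begin{proof}
Each differential is killed by $\gamma^j-1$, for some $1\leqslant j\leqslant n-1$ and all $\gamma\in\Z_p^\times$. This gives the first assertion. It also gives 1), on taking for $\gamma$ a primitive root modulo $p$. In case 2), the modules $M^k_{(p)}$ are torsion-free by (P2), so the differentials vanish.

In case 3), $M^1_{(p)}=0$ and $M^6_{(p)}$ is torsion-free. So only differentials starting from $M^0$ or $M^2$ can be non-zero. As $h^{0,2}=0$, the second \'etale cohomology is generated by classes of line bundles. These extend to $\XX$, where they are differences of very ample bundles. By (P2), $M^0_{(p)}$ and $M^2_{(p)}$ are therefore generated by pull-backs from projective spaces. The spectral sequence of a projective space degenerates by parity, and we conclude by functoriality.
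\end{proof}

The next proposition is the main point of this section. The lattice $\lambda(\XX)$ is not visibly categorical. We show that it becomes so after division by $\epsilon_X$.

\begin{prop}
\label{prop-lattice}
Let $\XX$ and $\YY$ be two models as above, each satisfying one of the conditions of Lemma \ref{lem-degen}. Let $\Phi:D^b(X)\to D^b(Y)$ be a Fourier-Mukai equivalence over $K$. Then $\Phi$ maps $\kappa(\XX)$ onto $\kappa(\YY)$, and maps the lattice
\[
\lambda(\XX)^4\otimes\epsilon_X^{-1}\subset\mu(X)^2
\]
onto $\lambda(\YY)^4\otimes\epsilon_Y^{-1}$.
\end{prop}

\begin{proof}
\step{1} We extend the action of $\Phi$ to integral invariants.

The scheme $\XX\times_R\YY$ is regular. So the kernels of $\Phi$ and $\Phi^{-1}$ extend to perfect complexes $\mathscr{P}$ and $\mathscr{Q}$. These need not define equivalences. However, the convolution $\mathscr{Q}\circ\mathscr{P}$ agrees with $\OO_\Delta$ on the generic fiber. So in $K_0(\XX\times_R\XX)$,
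\[
[\mathscr{Q}\circ\mathscr{P}]-[\OO_\Delta]=\iota_*\beta
\]
for some class $\beta$ on the special fiber, where $\iota$ denotes its inclusion. The normal bundle of the special fiber is trivial, so $\iota^*\iota_*\beta=0$.

The action of a kernel on Hochschild homology depends only on its class in $K_0$. Hence $\mathscr{Q}\circ\mathscr{P}$ acts as the identity on the Hochschild homology of the special fiber. The same holds for $\mathscr{P}\circ\mathscr{Q}$. By Nakayama's lemma, $\mathscr{P}$ induces an equivalence of perfect complexes $\HH(\XX)\to\HH(\YY)$. In degree $n$, this gives the assertion on $\kappa$.

The cone of the map induced by $\mathscr{P}$ on $\THH$ is bounded below. By (P3), a class of degree $2$ acts invertibly on it, so it is zero. All these maps are equivariant for the circle action. Therefore $\mathscr{P}$ induces isomorphisms on the $R$-modules $\HC^-_l$ and on the $\SSS$-modules $\TP_l$, for all $l$. It need not respect the filtrations of (P3).

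Consequently, the following lattices are preserved by $\Phi$:
\begin{equation}
\label{eq-inv}
\begin{gathered}
A=\bigotimes_{l\geqslant-2n}(\det\HC^-_l)^{(-1)^l},\qquad
B_l=(\det\TP_l)\otimes_\SSS R\quad(l=0,1),\\
D=\det\big(\TP_{-2n-1}[\xi]\big).
\end{gathered}
\end{equation}
Here $\HC^-_l=0$ for $l>n$. The modules $\TP_l[1/p]$ are free by Lemma \ref{lem-degen}, so $D$ is a lattice in $K$.

\step{2} We compute $A$ from the filtration.

Set $T=\TP/\Fil^0\TP$. By (P3), the cofiber of $\xi$ on $T$ is
\[
\overline T=\HP/\Fil^0\HP=\HC^-/\Fil^0\HC^- .
\]
The homotopy groups of $\Fil^0\HC^-$ and $\Fil^0\TP$ vanish in degrees less than $-2n$. It follows that $\pi_{-2n-1}T=\TP_{-2n-1}$, and that
\begin{equation}
\label{eq-s1}
A=\det(\Fil^0\HC^-)\otimes\bigotimes_{l\geqslant-2n}(\det\pi_l\overline T)^{(-1)^l}.
\end{equation}

The sheaf $\Omega^i$ occurs in $\gr^m\HC^-$ for exactly $i+1$ values of $m\geqslant0$. Hence
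\begin{equation}
\label{eq-s2}
\det(\Fil^0\HC^-)=\lambda(\XX)\otimes\det R\Gamma_\dR(\XX/R)=\lambda(\XX)\otimes\bigotimes_k\Lambda_k^{(-1)^k},
\end{equation}
where the second equality comes from (P2).

Next, we have exact sequences
\[
0\to\pi_lT/\xi\to\pi_l\overline T\to(\pi_{l-1}T)[\xi]\to0 .
\]
Apply \eqref{eq-basechange} to each $\pi_lT$. In the alternating product the $\xi$-torsion terms cancel in pairs, except for the lowest one. So
\begin{equation}
\label{eq-s3}
\bigotimes_{l\geqslant-2n}(\det\pi_l\overline T)^{(-1)^l}=D\otimes\bigotimes_{l\geqslant-2n}\big((\det\pi_lT)\otimes_\SSS R\big)^{(-1)^l}.
\end{equation}

By Lemma \ref{lem-degen}, the spectral sequences of $\TP$ and $T$ degenerate at every prime of height one. Therefore $\det\pi_lT=\bigotimes_{m<0}\det M^{2m-l}$, and
\begin{equation}
\label{eq-s4}
B_0=\bigotimes_{k\text{ even}}\Lambda_k,\qquad B_1=\bigotimes_{k\text{ odd}}\Lambda_k .
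\end{equation}
For $0\leqslant k\leqslant2n$, there are $n-\lceil k/2\rceil$ integers $m<0$ with $2m-k\geqslant-2n$. Combining \eqref{eq-s1}--\eqref{eq-s3}, we get
\[
A=\lambda(\XX)\otimes D\otimes\bigotimes_k\Lambda_k^{(-1)^k(n+1-\lceil k/2\rceil)} .
\]
Squaring and using \eqref{eq-s4}, we obtain
\begin{equation}
\label{eq-key}
\lambda(\XX)^2\otimes\bigotimes_k\Lambda_k^{-(-1)^kk}=A^2\otimes B_0^{-2n-2}\otimes B_1^{2n+1}\otimes D^{-2}.
\end{equation}

\step{3} We compare the two sides of \eqref{eq-key} over $K$.

In characteristic zero, the filtrations of (P3) on $\HC^-$ and $\HP$ split. We have
\[
\HC^-_l(X)=\bigoplus_mF^mH_\dR^{2m-l}(X),\qquad\HP_l(X)=\bigoplus_mH^{2m-l}_\dR(X).
\]
These groups also carry the filtration given by the circle action, with graded pieces $\HH_r(X)$ for $r\equiv l\pmod 2$, and $r\geqslant l$ in the case of $\HC^-_l$. This filtration is preserved by $\Phi$. On each summand it induces the Hodge filtration, up to a shift.

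So the identifications of determinant lines used in Step 2 agree with those given by the circle action, and the latter commute with $\Phi$. Under them, $\det\HH_r$ occurs in $A\otimes K$ with exponent $(-1)^r(n+1+\lfloor r/2\rfloor)$. Both sides of \eqref{eq-key} are thus lattices in $\mu(X)$, on which $\Phi$ acts through Hochschild homology.

The right hand side of \eqref{eq-key} is preserved by $\Phi$, by Step 1. The square of the left hand side is $\lambda(\XX)^4\otimes\epsilon_X^{-1}$, by Lemma \ref{lem-Lambda}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-unit}}

The lines $\lambda$ and $\kappa$ define line bundles $\lambda(\XX)$ and $\kappa(\XX)$ on $S$, compatible with base change. For $\kappa$, note that $K_{\XX/S}$ is pulled back from $S$, since it is trivial on the generic fiber and $\XX\to S$ is smooth with connected fibers over a regular base. The lines $\mu$ and $\nu$ and the section $\epsilon$ are defined over $S_\Q$.

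For a Calabi-Yau manifold $X$, the Quillen-BCOV metric on $\lambda(X)$ of \cite{efm,efm2} satisfies
\begin{equation}
\label{eq-QB}
\log\|\ell\|^2=\tau(X)+\log|\ell|^2-\sum_k(-1)^kk\log v_k+\text{(a quadratic number)},
\end{equation}
where $|\cdot|$ is the $L^2$-metric. We use the arithmetic Riemann-Roch theorem \cite[Theorem 7]{gs} in the form given in \cite[Theorem 2.3]{efm2}: the Hermitian line bundle $\lambda(\XX)^{12}\otimes\kappa(\XX)^{-\chi}$ is a torsion element of $\widehat{\Pic}(S)$. Here $\chi=\chi(X_s)$, and $\kappa$ has its $L^2$-metric.

\begin{proof}[Proof of Theorem \ref{thm-unit}]
\step{1} We express $\widehat\tau$ as a norm on categorical lines.

For some $w\geqslant1$, the line bundle $(\lambda(\XX)^{12}\otimes\kappa(\XX)^{-\chi})^w$ has a nowhere vanishing section over $S$ of norm $1$ on $S(\C)$. We take the same $w$ for $\YY$. Dividing this section by $\epsilon^{3w}$ and using \eqref{eq-split}, we get a nowhere vanishing section
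\[
\delta_\XX\in H^0\big(S_\Q,(\mu^6\otimes\kappa^{-\chi})^w\big).
\]
If $\ell^4=x\otimes\epsilon_X$ with $x\in\mu(X)^2$, then \eqref{eq-eps} and \eqref{eq-QB} show that $\log\|\ell\|^2$ equals $\widehat\tau(X)+\frac12\log|x|$ up to a quadratic number. Hence
\begin{equation}
\label{eq-delta}
\widehat\tau(X_s)=-\frac1{6w}\log|\delta_\XX(s)|+\text{(a quadratic number)}.
\end{equation}
We define $\delta_\YY$ in the same way. By Lemma \ref{lem-quad}, the two families have the same $\chi$ and the same quadratic number in \eqref{eq-delta}.

\step{2} We construct $u$.

The kernels of the equivalence at $s_0$ and of its inverse are defined over a finitely generated algebra over the function field of $S$. So are the isomorphisms expressing that they are inverse to each other. We specialize them to a closed point of this algebra and spread out. This gives a finite \'etale cover $U'\to U$ of a dense open subset $U\subset S_\Q$, and a relative Fourier-Mukai equivalence $\Phi$ over $U'$.

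Define an invertible function $u'$ on $U'$ by $\delta_\YY=u'\,\Phi(\delta_\XX)$. By Lemma \ref{lem-isom} and \eqref{eq-delta},
\[
\widehat\tau(X_s)-\widehat\tau(Y_s)=\frac1{6w}\log|u'(s')|
\]
for every $s'\in U'(\C)$ with image $s$. Let $u$ be the norm of $u'$, and set $N=6w\deg(U'/U)$. The required identity then holds on $U(\C)$.

By \eqref{eq-delta}, its left hand side is continuous on $S(\C)$. So $u$ has no zero or pole on $S_\Q$, and the identity holds on all of $S(\C)$.

\step{3} We show that $u$ has no vertical zero or pole outside $\Sigma$.

Let $\Gamma$ be an irreducible component of the fiber of $S$ over a prime $p\notin\Sigma$. Choose a finite extension $K$ of $\Q_p$, with ring of integers $R$, and a morphism $\Spec R\to S$ with the following properties: its generic point lands in $U$, and its closed point lands on $\Gamma$ and on no other component. Such a morphism exists because $S$ is flat over $\Z$. The valuation of $u$ at this point is a positive multiple of the order of $u$ along $\Gamma$.

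After enlarging $K$, all the points of $U'$ above it are $K$-rational, and the pulled-back models $\XX_R$ and $\YY_R$ satisfy one of the conditions of Lemma \ref{lem-degen}. By construction, $\delta_\XX$ generates the lattice
\[
\big(\lambda(\XX_R)^4\otimes\epsilon^{-1}\big)^{3w}\otimes\kappa(\XX_R)^{-\chi w},
\]
and similarly for $\delta_\YY$. By Proposition \ref{prop-lattice}, the value of $u'$ at each of these points is a unit of $R$. Hence $u$ has order zero along $\Gamma$. Since $S$ is normal, $u$ is invertible on $S[1/\Sigma]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-ex}}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
In each case, the general pair is derived equivalent by \cite{bc}, \cite{kuz} and \cite{kr} respectively. The threefold $X$ is the zero locus of a section of an ample vector bundle on a rational homogeneous variety. By the Lefschetz-Sommese theorem, $H_1(X,\Z)=0$ and $H_2(X,\Z)$ is torsion-free. So $H_1(X,\Z)=\Br(X)=0$, and the same holds for $Y$ by \cite{add}. Thus $\widehat\tau=\tau$ for both, and $\Sigma=\emptyset$.

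We shall realize the pairs over an open subscheme $S$ of a Grassmannian over $\Z$. We check that $S$ meets every characteristic, and that the complement of $S_\C$ is irreducible. The second property implies that invertible functions on $S_\C$ are constant. Corollary \ref{cor} then applies.

\smallskip
\noindent\textbf{Case a).}
Let $V=\Z^7$. The alternating forms of rank $4$ make up a subscheme $\mathrm{Pf}^\circ\subset\PP(\Lambda^2V^*)$, smooth over $\Z$ of relative dimension $17$. Its boundary is the locus of forms of rank $2$, which has relative dimension $10$. Let $S\subset\mathrm{Gr}(7,\Lambda^2V^*)$ be the open set of subspaces $\Pi$ such that
\begin{itemize}
\item[-] $\PP(\Pi^\perp)$ meets $\mathrm{Gr}(2,V)$ transversally;
\item[-] $\PP(\Pi)$ avoids the forms of rank $2$ and meets $\mathrm{Pf}^\circ$ transversally.
\end{itemize}
The two intersections define $\XX$ and $\YY$. Bertini's theorem for linear sections holds in every characteristic, so $S\to\Spec\Z$ is surjective.

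Over $\C$, the first condition implies the second \cite[Theorem 0.3]{bc}. So the complement of $S_\C$ is the set of $\Pi$ violating the first condition at some point of $\mathrm{Gr}(2,7)$. For a given point, these $\Pi$ form a Schubert variety. The complement is therefore the image of a bundle of Schubert varieties over $\mathrm{Gr}(2,7)$, and is irreducible.

\smallskip
\noindent\textbf{Cases b) and c).}
Let $\mathbb{F}$ be the split flag scheme $G_2/B$ in case b), and $\mathrm{Fl}(2,3;5)$ in case c). It is a projective bundle over each of the two relevant Grassmannians. A section of $\OO(1,1)$ induces a section of a vector bundle on each of them, and the zero loci are $X$ and $Y$. Over any field, either of these two sections is transversal to zero if and only if the corresponding divisor in $\mathbb{F}$ is smooth.

The bundle $\OO(1,1)$ is very ample in every characteristic, and its sections commute with base change \cite[II.4.5, II.8.5]{jan}. Let $S\subset\PP H^0(\mathbb{F},\OO(1,1))$ be the open set of smooth divisors. It meets every characteristic by Bertini's theorem. The complement of $S_\C$ is the dual variety of $\mathbb{F}_\C$, which is irreducible.
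\end{proof}

\end{document}
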